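# Everywhere Hölder regularity for fractional $p$-Laplace systems and nonlocal systems with Orlicz growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Behn, Diening, Nowak and Scharle proved that solutions of nonlocal systems with Orlicz growth are locally bounded, and asked whether they are Hölder continuous. We prove that they are, for every order $s\in(0,1)$ and in all dimensions. We allow measurable kernels and a right-hand side, and the estimate does not depend on the number of components. We also prove Hölder continuity up to the boundary, and for right-hand sides of critical growth under a sharp smallness condition.

## 1. Introduction

### Setting

Fix $n,N\ge1$, $0<s<1$, $1<p\le q<\infty$, $\Lambda\ge1$ and $\max\{1,n/(sp)\}<m<\infty$. The *data* are $n,s,p,q,\Lambda,m$; they do not include $N$.

Let $\phi$ be an N-function with $p\le t\phi'(t)/\phi(t)\le q$, and put $g(t)=\phi(t)/t$. Let $k(x,y)=k(y,x)$ be measurable with $\Lambda^{-1}\le k\le\Lambda$. Write $d=|x-y|$ and $\delta w=w(x)-w(y)$. For $u:\mathbb R^n\to\mathbb R^N$ set
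$$
\kappa(x,y)=k(x,y)\frac{\phi(|\delta u|/d^s)}{|\delta u|^2d^{n}},\qquad e_u(x)=\int_{\mathbb R^n}\kappa\,|\delta u|^2\,\mathrm dy,
$$
with $\kappa=0$ where $\delta u=0$. We write $u\in W^{s,\phi}(U)$ if $\int_U\phi(|u|)+\iint_{U\times U}\phi(|\delta u|/d^s)d^{-n}<\infty$.

Let $\Omega\subset\mathbb R^n$ be open and $f\in L^1_{\rm loc}(\Omega;\mathbb R^N)$. Suppose that $u\in W^{s,\phi}(U)$ for all open $U\Subset\Omega$, and that $g\big(|u(y)|(1+|y|)^{-s}\big)(1+|y|)^{-n-s}$ is integrable on $\mathbb R^n$. We call $u$ a *weak solution* of $\mathcal Lu=f$ in $\Omega$ if
$$
\iint_{\mathbb R^n\times\mathbb R^n}\kappa\,\delta u\cdot\delta\psi\,\mathrm dx\,\mathrm dy=\int_\Omega f\cdot\psi\,\mathrm dx \tag{1}
$$
for all bounded $\psi\in W^{s,\phi}(\mathbb R^n)$ with compact support in $\Omega$.

For $\phi(t)=t^p$ and $k=1$, this is the fractional $p$-Laplace system. Since $k$ is only measurable, it may depend on $u$. The system of [BDNS] is the case $f=0$ and $k=t\phi'(t)/\phi(t)$ evaluated at $t=|\delta u|/d^s$.

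For a ball $D$ with centre $x_0$ put
$$
\mathcal T_D=\int_{\mathbb R^n\setminus D}g\Big(\frac{|u(y)|}{|y-x_0|^s}\Big)\frac{\mathrm dy}{|y-x_0|^{n+s}} .
$$

### Previous results

For $N=1$, Hölder continuity is due to Di Castro, Kuusi and Palatucci [DKP] for power growth, and to [CKW, BKO] for Orlicz growth. See [KKP] for boundary continuity and [GJS] for gradient regularity. These results cannot be applied componentwise, because $\kappa$ depends on all components of $u$.

For systems, the best results I know are the following.

* Behn, Diening, Nowak and Scharle [BDNS, Theorem 1.2] prove local boundedness for their system. (Their statement allows $p=1$, but their proof assumes $p>1$.) They pose Hölder regularity as an open question.
* For $\phi(t)=t^p$, Hölder continuity follows from the Sobolev embedding if $sp>n$. Kim, Nowak and Sire [KNS, Remark 1.4] obtain it in the borderline case $sp=n$.
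* For $\phi(t)=t^2$ the principal part decouples. Caffarelli and Dávila [CD] prove Hölder estimates for linear translation invariant operators with right-hand sides of critical growth. This is a nonlocal version of theorems of Hildebrandt–Widman [HW] and Wiegner [W].
* De Filippis, Mingione and Nowak [DMN] prove partial regularity for nonlocal systems of quadratic growth without radial structure.

To my knowledge, even continuity of solutions of the fractional $p$-Laplace system was open in the general range $sp<n$, $p\ne2$.

### New results

**Theorem 1 (interior regularity).** *There are $\alpha\in(0,s)$ and $C$, depending only on the data, with the following property. Let $u$ be a weak solution of $\mathcal Lu=f$ in $\Omega$, let $B_r=B_r(x_0)\Subset\Omega$, and let $f\in L^m(B_r)$. Then*
$$
\|u\|_{L^\infty(B_{r/2})}+r^\alpha[u]_{C^{0,\alpha}(B_{r/2})}\le CR,
$$
*where*
$$
R=r^s\phi^{-1}\Big(\frac1{|B_r|}\int_{B_r}\phi\Big(\frac{|u|}{r^s}\Big)\Big)+r^sg^{-1}\Big(r^s\mathcal T_{B_r}+r^{s-n/m}\|f\|_{L^m(B_r)}\Big).
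$$
*Moreover, if $\mathcal Lu=0$ in $\mathbb R^n$ and $|u(x)|\le K(1+|x|)^{\alpha'}$ for some $K$ and $0\le\alpha'<\alpha$, then $u$ is constant.*

Since $g\le\phi'\le qg$, the quantities that bound $\sup|u|$ in [BDNS] also bound a Hölder norm.

**Theorem 2 (critical growth).** *Let $u\in L^\infty(\mathbb R^n)$ be a weak solution of $\mathcal Lu=f$ in $\Omega$. Suppose that, in $\Omega$,*
$$
|u|\le M,\qquad |f|\le a\,e_u+b,\qquad u\cdot f\le a^*e_u+Mb,
$$
*where $M>0$, $a\ge0$, $a^*\in\mathbb R$ and $0\le b\in L^m_{\rm loc}(\Omega)$. If $a^*+aM<2$, then $u\in C^{0,\alpha}_{\rm loc}(\Omega)$, with $\alpha>0$ depending only on the data, $a^*$ and $aM$. The conclusion can fail if $a^*+aM=2$.*

For example, weakly fractional $p$-harmonic maps into the unit sphere solve $\mathcal Lu=e_uu$. Suppose $u\cdot\xi\ge t$ in $\Omega$ for a unit vector $\xi$ and some $t\in(0,1)$. Then Theorem 2 applies to $u-t\xi$ with $a=1$ and $a^*=M=\sqrt{1-t^2}$. So these maps are Hölder continuous whenever their image lies in a compact subset of an open hemisphere.

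**Theorem 3 (boundary regularity).** *Let $\Omega$ be bounded, and suppose there is $\nu_0>0$ with $|B_r(x_0)\setminus\Omega|\ge\nu_0|B_r|$ for all $x_0\in\partial\Omega$ and $0<r\le1$. Let $f\in L^m(\Omega)$, and let $u_0\in C^{0,\alpha_0}(\mathbb R^n;\mathbb R^N)$ be bounded, $\alpha_0>0$. Suppose that $u\in W^{s,\phi}_{\rm loc}(\mathbb R^n)$ equals $u_0$ outside $\Omega$, and that (1) holds for all bounded $\psi\in W^{s,\phi}(\mathbb R^n)$ vanishing outside $\Omega$. Then $u\in C^{0,\alpha}(\mathbb R^n)$, with $\alpha>0$ depending only on the data, $\nu_0$ and $\alpha_0$.*

The exponents obtained are small, and the proof is not uniform as $s\to1$.

### Method

Suppose $|u|\le1$. The vectorial De Giorgi iteration lowers this bound to $1-\varepsilon/2$ if the set $\{|u|>1-\varepsilon\}$ has measure below a *power* of $\varepsilon$ (Lemma 6). The scalar arguments do not give so much smallness.

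The new step is Lemma 7: if the energy density is bounded below, that set is smaller than any prescribed power of $\varepsilon$. If instead the energy density is small at a single point, then by nonlocality $u$ is close in measure to a constant. In both cases the image of a smaller ball lies in a smaller ball.

Radial test functions are used as in [BDNS]. The iteration with shrinking balls in the target goes back to Caffarelli [Ca]; see also [CD]. In the scalar case, nonlocal interactions were used to shrink level sets in [CCV, Co].

## 2. Preliminaries

Pointwise statements hold almost everywhere. For $t,\tau\ge0$,
$$
\min\{\tau^p,\tau^q\}\phi(t)\le\phi(\tau t)\le\max\{\tau^p,\tau^q\}\phi(t).
$$
The same holds for $g$ with exponents $p-1$ and $q-1$. We use these bounds without comment.

Since $g$ is increasing, $g(t)\tau\le\phi(t)+\phi(\tau)$. Replacing $\tau$ by $\tau/(\varepsilon\eta)$ gives
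$$
\eta^{q-1}g(t)\tau\le\varepsilon\eta^q\phi(t)+\varepsilon^{1-q}\phi(\tau)\qquad(0<\varepsilon,\eta\le1). \tag{2}
$$

### A class of functions

Let $D$ be a ball and $u\in W^{s,\phi}(D)$. Put
$$
e(x)=\int_D\kappa|\delta u|^2\,\mathrm dy,\qquad \Phi=\phi(|u|),\qquad A_\lambda=\{x\in D:|u(x)|>\lambda\}.
$$
Then $e\in L^1(D)$. Neither $\kappa$ nor $e$ changes when a constant vector is subtracted from $u$.

Fix $\theta\in(0,1]$. For a ball $B\subset D$, a number $\ell\ge0$ and $0\le b\in L^m(B)$, we write $u\in\mathcal S(B,\ell,b)$ if
$$
\theta\int_D e\,\zeta+\frac12\iint_{D\times D}\kappa\,\delta(|u|^2)\,\delta\zeta\le\int_B b\,|u|\,\zeta \tag{3}
$$
for all $\zeta=\eta\,h(|u|)$ of the following form:

* $\eta\ge0$ is Lipschitz with compact support in $B$;
* $h:[0,\infty)\to[0,1]$ is Lipschitz and nondecreasing, vanishes on $[0,\ell]$, and equals $1$ near infinity.

The map $\xi\mapsto h(|\xi|)\xi$ is Lipschitz, so $\zeta u\in W^{s,\phi}(\mathbb R^n)$. The identity
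$$
\delta u\cdot\delta(\zeta u)=\tfrac12\big(\zeta(x)+\zeta(y)\big)|\delta u|^2+\tfrac12\,\delta(|u|^2)\,\delta\zeta \tag{4}
$$
and (2) then show that the double integral in (3) converges absolutely.

### Scaling

To *rescale with centre $x_0$, radius $r$ and height $R$* is to put $T=Rr^{-s}$ and
$$
\tilde u(x)=\frac{u(x_0+rx)}R,\qquad \tilde\phi(t)=\frac{\phi(Tt)}{\phi(T)},\qquad \tilde b(x)=\frac{r^s\,b(x_0+rx)}{g(T)} .
$$
We transform $f$ like $b$, and $k$ and $D$ by the change of variables. The data are unchanged, $\tilde\phi(1)=1$, and (1) is preserved.

Each term of (3) is multiplied by $r^{-n}/\phi(T)$. Hence $u\in\mathcal S(B_r(x_0),\ell,b)$ becomes $\tilde u\in\mathcal S(B_1,\ell/R,\tilde b)$, and
$$
\|\tilde b\|_{L^m(B_1)}=\frac{r^{s-n/m}}{g(Rr^{-s})}\|b\|_{L^m(B_r(x_0))}. \tag{5}
$$

### A Sobolev inequality on level sets

Let $m'=m/(m-1)$. Since $1/m<\min\{1,sp/n\}$, we can fix $\chi\in(m',\infty)$ and $\sigma\in(0,s)$ with $1-1/\chi<\sigma p/n$. The fractional Sobolev embedding [DPV] gives $W^{\sigma,p}(B_r)\hookrightarrow L^{p\chi}(B_r)$, uniformly for $\frac12\le r\le1$.

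**Lemma 4.** *Let $B_1\subset D$ and $u\in W^{s,\phi}(D)$. Then $\Phi\in L^\chi(B_1)$. For $0<\lambda<\lambda'$ and $\frac12\le r\le1$,*
$$
(1-\lambda/\lambda')^p\,\|\Phi\|_{L^\chi(A_{\lambda'}\cap B_r)}\le C\int_{A_\lambda\cap B_r}(e+\Phi),
$$
*with $C$ depending only on the data.*

*Proof.* Let $\Psi=\phi^{1/p}$. Then $\Psi(t)/t$ is nondecreasing and $\Psi'(t)\le\frac qp\Psi(t)/t$. For $\lambda\ge0$ put $w=(\Psi(|u|)-\Psi(\lambda))_+$. If $|u(x)|\ge|u(y)|$ and $\delta w\ne0$, then $x\in A_\lambda$ and
$$
\frac{|\delta w|}{d^s}\le\frac qp\,\frac{\Psi(|u(x)|)}{|u(x)|}\,\frac{|\delta u|}{d^s}\le\frac qp\max\Big\{\Psi(|u(x)|),\Psi\Big(\frac{|\delta u|}{d^s}\Big)\Big\}.
$$
Raise this to the power $p$, multiply by $d^{(s-\sigma)p-n}$, and integrate over $B_r\times B_r$ using symmetry. Since also $w^p\le\Phi\mathbf 1_{A_\lambda}$, we get
$$
\|w^p\|_{L^\chi(B_r)}\le C\|w\|^p_{W^{\sigma,p}(B_r)}\le C\int_{A_\lambda\cap B_r}(e+\Phi).
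$$
Taking $\lambda=0$ proves the first claim. The second follows because $w\ge(1-\lambda/\lambda')\Psi(|u|)$ on $A_{\lambda'}$. ∎

### Localising the equation

Let $u$ be a weak solution and $D=B_\varrho(x_0)\Subset\Omega$. For $x$ in the concentric ball $\frac78D$ put
$$
f_D(x)=-2\int_{\mathbb R^n\setminus D}\kappa\,\delta u\,\mathrm dy .
$$
In this integral $|y-x_0|/8\le d\le2|y-x_0|$ and $\kappa|\delta u|=k\,g(|\delta u|/d^s)d^{-n-s}$. Therefore, on $\frac78D$,
$$
|f_D|\le2\int_{\mathbb R^n\setminus D}\kappa|\delta u|\,\mathrm dy\le C\mathcal T_D+C\varrho^{-s}g(\varrho^{-s}|u|),\qquad f_D\cdot u\le C\mathcal T_D|u|. \tag{6}
$$
For the last bound, note that $-\delta u\cdot u(x)\le0$ unless $|u(y)|>|u(x)|$, and in that case $|\delta u|\le2|u(y)|$.

Let $c\in\mathbb R^N$ and $v=u-c$. Let $\zeta=\eta\,h(|v|)$ be as above, with $\eta$ supported in $\frac78D$. Testing (1) with $\psi=\zeta v$ and using (4) gives
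$$
\int_D e\,\zeta+\frac12\iint_{D\times D}\kappa\,\delta(|v|^2)\,\delta\zeta=\int(f+f_D)\cdot v\,\zeta. \tag{7}
$$

This test is allowed if $u$ is bounded in $D$. Identity (7) also holds for unbounded $u$ if $f\in L^m(D)$. To see this, test with the projection $\psi_j$ of $\psi$ onto $\{|\xi|\le j\}$, which satisfies $|\psi_j|\le|\psi|$ and $|\delta\psi_j|\le|\delta\psi|$. By Lemma 4 and scaling, $\psi\in L^{m'}$. By (2) and (6), $\kappa|\delta u||\delta\psi|$ is integrable. So dominated convergence applies as $j\to\infty$.

## 3. Level-set estimates

In Sections 3 and 4 we assume $\phi(1)=1$ and $B_1\subset D$. Constants may depend on the data and on $\theta$, but not on $D$.

**Lemma 5.** *Let $u\in\mathcal S(B_1,\frac14,b)$, $\lambda\ge\frac12$, $0<r<r'\le1$ and $0<\rho\le(r'-r)/2$. Then*
$$
\int_{A_\lambda\cap B_r}e\le\frac{C\rho^{1-s}}{(r'-r)^q}\int_{A_\lambda\cap B_{r'}}\Phi+C\int_{A_\lambda\cap B_{r'}}\big(F_\rho+b|u|\big),
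$$
*where*
$$
F_\rho(x)=\int_{D\setminus B_\rho(x)}G(x,y)\,\mathrm dy,\qquad G(x,y)=\kappa(x,y)\big(|u(y)|^2-|u(x)|^2\big)_+ .
$$

*Proof.* Choose $0\le\eta\le1$ equal to $1$ on $B_r$, vanishing outside $B_{(r+r')/2}$, with Lipschitz constant $L=2/(r'-r)$. Let $h$ be as in the definition of $\mathcal S$, with $h=0$ on $[0,\lambda]$. Put $H=h(|u|)$ and $\zeta=\eta^qH$. By (3) and symmetry,
$$
\theta\int e\,\zeta\le\iint_{D\times D}G\,\delta\zeta+\int b|u|\zeta .
$$
Since $\delta\zeta\le\zeta(x)$, the region $d\ge\rho$ contributes at most $\int_{A_\lambda\cap B_{r'}}F_\rho$.

Now suppose $d<\rho$ and $G\,\delta\zeta>0$. Then $\zeta(x)>0$ and $|u(y)|>|u(x)|$. Hence $y\in A_\lambda\cap B_{r'}$ and $H(y)\ge H(x)$. It follows that
$$
\delta\zeta\le H(x)\big(\eta(x)^q-\eta(y)^q\big)\le qH(x)\eta(x)^{q-1}Ld .
$$
Also $|u(y)|^2-|u(x)|^2\le2|u(y)||\delta u|$. By (2) with $\varepsilon=\theta/(4q)$,
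$$
\begin{aligned}
G\,\delta\zeta&\le2q\,k\,H(x)\eta(x)^{q-1}g\Big(\frac{|\delta u|}{d^s}\Big)\,Ld^{1-s}|u(y)|\,d^{-n}\\
&\le\frac\theta2\,\zeta(x)\,\kappa|\delta u|^2+CL^q\,\Phi(y)\,d^{1-s-n}.
\end{aligned}
$$
The first term contributes at most $\frac\theta2\int e\zeta$, which we absorb on the left. Integrating first in $x$, the second contributes at most $CL^q\rho^{1-s}\int_{A_\lambda\cap B_{r'}}\Phi$. Finally, let $h$ increase to $\mathbf 1_{(\lambda,\infty)}$. ∎

For a function $w\ge0$ put
$$
\mathcal K(w)=\int_D\phi\Big(\frac{w(y)}{(1+|y|)^s}\Big)\frac{\mathrm dy}{(1+|y|)^n}.
$$
If $x\in B_1$, $0<\rho\le1$ and $d\ge\rho$, then $1+|y|\le3d/\rho$. Hence
$$
\int_{D\setminus B_\rho(x)}\phi\Big(\frac{2w(y)}{d^s}\Big)\frac{\mathrm dy}{d^n}\le C\rho^{-n-q}\mathcal K(w). \tag{8}
$$
Put $Z(y)=1+|y|^{s/2}$. Since $2Z(y)(1+|y|)^{-s}\le4(1+|y|)^{-s/2}$, we have $\mathcal K(2Z)\le K_0$ for a constant $K_0$ depending only on the data.

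**Lemma 6 (De Giorgi lemma with polynomial loss).** *There is $\beta>1$, and for each $K\ge0$ there is $\varepsilon_*>0$, such that the following holds. Let $u\in\mathcal S(B_1,\frac14,b)$ with $\|b\|_{L^m(B_1)}\le1$ and $\mathcal K(|u|)\le K$. If $\frac12\le\lambda\le1$, $0<\varepsilon\le1$ and*
$$
\int_{A_\lambda\cap B_{3/4}}\Phi\le\varepsilon_*\,\varepsilon^\beta,
$$
*then $|u|\le\lambda+\varepsilon$ in $B_{1/2}$.*

*Proof.* Here $C$ may depend on $K$. Where $G>0$ we have $|\delta u|\le2|u(y)|$, so
$$
G\le2|u(y)|\,\kappa|\delta u|\le\Lambda\,\phi(2|u(y)|/d^s)\,d^{-n}.
$$
Thus $F_\rho\le C\rho^{-n-q}$ in $B_1$, by (8).

For $0\le t\le1$ define
$$
E_t=A_{\lambda+t\varepsilon}\cap B_{(3-t)/4},\qquad Y(t)=\|\Phi\|_{L^\chi(E_t)},\qquad I(t)=\int_{E_t}\Phi .
$$
Both $Y$ and $I$ are finite and nonincreasing. On $E_0$ we have $|u|>\frac12$, and so $1+|u|\le C\Phi$.

Let $0\le t<t'\le1$. Apply Lemma 4 with levels $\lambda+t\varepsilon$ and $\lambda+t'\varepsilon$ and radius $r=(3-t')/4$. Then apply Lemma 5 at level $\lambda+t\varepsilon$ with $r'=(3-t)/4$ and $\rho=(t'-t)/8$. With $\gamma=n+p+q$, this gives
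$$
Y(t')\le\frac{C\varepsilon^{-p}}{(t'-t)^\gamma}\int_{E_t}(1+b)\Phi\le\frac{C\varepsilon^{-p}}{(t'-t)^\gamma}\|\Phi\|_{L^{m'}(E_t)} .
$$
Define $\vartheta\in(0,1)$ by $1/m'=\vartheta+(1-\vartheta)/\chi$. By interpolation,
$$
Y(t')\le Q\,(t'-t)^{-\gamma}\,Y(t)^{1-\vartheta}I(t)^\vartheta,\qquad Q=C\varepsilon^{-p}. \tag{9}
$$

We iterate (9) twice. First, for $j\ge1$,
$$
Y(2^{-j})\le Q\,2^{(j+1)\gamma}I(0)^\vartheta\,Y(2^{-j-1})^{1-\vartheta}.
$$
Since $Y$ is bounded and $\sum_{j\ge0}(1-\vartheta)^j=1/\vartheta$, iteration yields $Y(\frac12)\le CQ^{1/\vartheta}I(0)$.

Second, put $Y_j=Y(1-2^{-j-1})$ and $\nu=\vartheta(\chi-1)>0$. Since $\Phi\ge2^{-q}$ on $E_0$, we have $I(t)\le CY(t)^\chi$. So (9) gives
$$
Y_{j+1}\le CQ\,2^{j\gamma}Y_j^{1+\nu}.
$$
If $Y_0\le(CQ)^{-1/\nu}2^{-\gamma/\nu^2}$, induction shows $Y_j\le2^{-j\gamma/\nu}Y_0$, and hence $|E_1|=0$. By the first iteration, this condition on $Y_0=Y(\frac12)$ holds if $\beta=p(1/\vartheta+1/\nu)$ and $\varepsilon_*$ is small enough. ∎

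**Lemma 7 (energy forces a strict decrease).** *For each $\mu>0$ there is $\varepsilon_0\in(0,\frac12)$ with the following property. Suppose $u\in\mathcal S(B_1,\frac14,b)$ and*
$$
\|b\|_{L^m(B_1)}\le\varepsilon_0,\qquad |u(y)|\le1+\varepsilon_0|y|^{s/2}\ \text{ in }D,\qquad e\ge\mu\ \text{ in }A_{1/2}\cap B_1 .
$$
*Then $|u|\le1-\varepsilon_0$ in $B_{1/2}$.*

*Proof.* Let $\varepsilon\in(0,\frac12)$, to be chosen small. Put $\varepsilon_0=\varepsilon^{\beta+1}\le\varepsilon/2$ and $A=A_{1-\varepsilon}$. Note that $|u|\le Z$ in $D$.

We first show that $F_\rho$ is small on $A\cap B_1$. Let $x\in A\cap B_1$ and $|u(y)|>|u(x)|$. Write $Z=Z(y)$ and $t=|\delta u|/(2Z)\in(0,1]$. We have $|u(y)|-|u(x)|\le\min\{|\delta u|,\varepsilon Z\}$. Hence
$$
|u(y)|^2-|u(x)|^2\le4Z^2\min\{t,\varepsilon\},\qquad \kappa\le\Lambda\,\frac{t^{p-2}\,\phi(2Z/d^s)}{4Z^2d^n}.
$$
Let $\gamma_0=\min\{1,p-1\}$. Then $t^{p-2}\min\{t,\varepsilon\}\le t^{p-1-\gamma_0}\varepsilon^{\gamma_0}\le\varepsilon^{\gamma_0}$. By (8),
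$$
F_\rho\le C\varepsilon^{\gamma_0}\rho^{-n-q}\quad\text{in }A\cap B_1 .
$$

Choose $\rho=\varepsilon^{\gamma_0/(2n+2q)}$ and put $\gamma_1=(1-s)\gamma_0/(2n+2q)$. Then $\rho^{1-s}=\varepsilon^{\gamma_1}$, and $F_\rho\le C\varepsilon^{\gamma_1}$ in $A\cap B_1$. Let $V(r)=|A\cap B_r|$. Since $e\ge\mu$ and $|u|\le2$ in $A\cap B_1$, Lemma 5 gives
$$
\mu V(r)\le\frac{C\varepsilon^{\gamma_1}}{(r'-r)^q}V(r')+C\varepsilon_0\qquad\text{whenever }r+2\rho\le r'\le1. \tag{10}
$$

Fix an integer $J\ge2(\beta+1)/\gamma_1$; it does not depend on $\varepsilon$. Take $\varepsilon$ so small that $\rho\le1/(8J)$ and $C(4J)^q\varepsilon^{\gamma_1/2}\le\mu$. For $r'-r=1/(4J)$, (10) becomes
$$
V(r)\le\varepsilon^{\gamma_1/2}V(r')+C\varepsilon_0/\mu .
$$
Applying this $J$ times between the radii $\frac34$ and $1$, we obtain
$$
\int_{A\cap B_{3/4}}\Phi\le2^qV(\tfrac34)\le2^q\big(|B_1|+CJ/\mu\big)\,\varepsilon^{\beta+1}.
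$$
For small $\varepsilon$ this is at most $\varepsilon_*(\varepsilon/2)^\beta$, where $\varepsilon_*$ corresponds to $K=K_0$. Lemma 6, with level $1-\varepsilon$ and increment $\varepsilon/2$, gives $|u|\le1-\varepsilon/2\le1-\varepsilon_0$ in $B_{1/2}$. ∎

## 4. Decay of oscillation

Fix $\omega\in(0,\frac14]$. Constants in this section may also depend on $\omega$.

**Lemma 8.** *There is $\varepsilon_1\in(0,\frac12)$ with the following property. Suppose that $u-c\in\mathcal S(B_1,0,b)$ for all $|c|\le\omega$, and that*
$$
\|b\|_{L^m(B_1)}\le\varepsilon_1,\qquad |u|\le1\ \text{ in }B_1,\qquad |u(y)|\le1+\varepsilon_1|y|^{s/2}\ \text{ in }D.
$$
*Then for each $\tau\in(0,\varepsilon_1]$ there is $c\in\mathbb R^N$ with $|c|\le\tau/(1-\omega)$ and $|u-c|\le1-\tau$ in $B_{1/2}$.*

*Proof.* We choose $\mu>0$ below, and then put $\varepsilon_1=\min\{\varepsilon_0(\mu),\omega(1-\omega)\}$. If $e\ge\mu$ almost everywhere in $B_1$, Lemma 7 gives the claim with $c=0$.

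Otherwise there is $x_1\in B_1$ such that $e(x_1)<\mu$ and $z=u(x_1)$ satisfies $|z|\le1$. Since $|x_1-y|\le2$ for $y\in B_1$,
$$
\int_{B_1}\phi(|u-z|)\le Ce(x_1)\le C\mu .
$$
Put $v=u-\omega z=(1-\omega)u+\omega(u-z)$ and $\lambda=1-\omega+\omega^2/2$. In $B_1$ we have $|v|\le2$, and $|v|>\lambda$ implies $|u-z|>\omega/2$. By Chebyshev's inequality,
$$
\int_{B_1\cap\{|v|>\lambda\}}\phi(|v|)\le C\omega^{-q}\mu .
$$
Moreover $|v|\le2Z$ in $D$, so $\mathcal K(|v|)\le K_0$.

Choose $\mu$ with $C\omega^{-q}\mu\le\varepsilon_*(\omega^2/2)^\beta$. This choice does not involve $\varepsilon_1$. Lemma 6 gives $|v|\le1-\omega(1-\omega)$ in $B_{1/2}$. Finally put $t=\tau/(\omega(1-\omega))\le1$ and $c=t\omega z$. Then $|c|\le\tau/(1-\omega)$, and in $B_{1/2}$
$$
|u-c|=|(1-t)u+tv|\le1-\tau. \qquad∎
$$

**Proposition 9.** *Let $\alpha>0$ satisfy*
$$
\alpha\le s\varepsilon_1/12,\qquad \alpha(p-1)\le sp-n/m. \tag{11}
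$$
*Suppose $|u|\le1$ in $D$ and $\|b\|_{L^m(B_1)}\le\varepsilon_1$. Suppose also that $u-c\in\mathcal S(B_r,0,b)$ whenever $0<r\le1$ and*
$$
|c|+\|u-c\|_{L^\infty(B_r)}\le1+4\omega .
$$
*Then $\operatorname{osc}_{B_r}u\le4r^\alpha$ for $0<r\le1$.*

*Proof.* Let $r_j=2^{-j}$ and $R_j=r_j^\alpha$. Starting from $c_0=0$, we construct vectors $c_j$ with
$$
|u-c_j|\le R_j\ \text{ in }B_{r_j},\qquad |c_j-c_{j-1}|\le\frac{R_{j-1}-R_j}{1-\omega}\quad(j\ge1).
$$
The first property proves the proposition.

Given $c_0,\dots,c_j$, rescale $u-c_j$ with centre $0$, radius $r_j$ and height $R_j$. The resulting $\tilde u$ satisfies $|\tilde u|\le1$ in $B_1$. We check the other hypotheses of Lemma 8.

*Growth.* Let $y\in\tilde D$ with $|y|\ge1$. Let $i\in\{0,\dots,j\}$ be the largest index with $r_jy\in B_{r_i}$, or $i=0$ if there is none. Then $r_i\le2r_j|y|$, $|u(r_jy)-c_i|\le R_i$ and $|c_i-c_j|\le2(R_i-R_j)$. By concavity, $t^\alpha-1\le\frac{2\alpha}s(t^{s/2}-1)$ for $t\ge1$. Therefore
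$$
|\tilde u(y)|\le1+3\Big(\frac{R_i}{R_j}-1\Big)\le1+3\big((2|y|)^\alpha-1\big)\le1+\frac{12\alpha}s|y|^{s/2}\le1+\varepsilon_1|y|^{s/2}. \tag{12}
$$

*Right-hand side.* By (5), (11) and $g(r_j^{\alpha-s})\ge r_j^{(\alpha-s)(p-1)}$,
$$
\|\tilde b\|_{L^m(B_1)}\le r_j^{\,sp-n/m-\alpha(p-1)}\|b\|_{L^m(B_1)}\le\varepsilon_1. \tag{13}
$$

*Centres.* If $|c'|\le\omega$ and $c=c_j+R_jc'$, then
$$
|c|+\|u-c\|_{L^\infty(B_{r_j})}\le\frac{1-R_j}{1-\omega}+R_j+2\omega\le1+4\omega .
$$
Hence $\tilde u-c'\in\mathcal S(B_1,0,\tilde b)$.

Lemma 8 with $\tau=1-2^{-\alpha}\le\varepsilon_1$ now gives a vector $\tilde c$. The vector $c_{j+1}=c_j+R_j\tilde c$ has the required properties. ∎

## 5. Proofs of the theorems

### Proof of Theorem 1

Take $\theta=1$, $\omega=\frac14$ and $\alpha$ as in (11). We may assume $R>0$. After rescaling with centre $x_0$, radius $r$ and height $R$, we have
$$
\phi(1)=1,\qquad \int_{B_1}\phi(|u|)\le|B_1|,\qquad \mathcal T_{B_1}+\|f\|_{L^m(B_1)}\le1 .
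$$

*Boundedness.* Take $D=B_1$. By (7) with $c=0$ and the last bound in (6), we have $u\in\mathcal S(B,0,|f|+C)$ for every ball $B\subset B_{7/8}$. Rescale with centre $x_1\in B_{3/4}$, radius $\frac18$ and height $M\ge1$. Then
$$
\mathcal K(|\tilde u|)\le\int_{\tilde D}\tilde\phi(|\tilde u|)\le CM^{-p},\qquad \|\tilde b\|_{L^m(B_1)}\le CM^{1-p}.
$$
For $M$ large, depending only on the data, Lemma 6 applies with $K=\lambda=\varepsilon=1$. It gives $|u|\le2M$ in $B_{1/16}(x_1)$. Hence $|u|\le2M$ in $B_{3/4}$.

*Hölder continuity.* Now take $D=B_{3/4}$. Since $g\le1+\phi$, we have $\mathcal T_D\le C$. So $|f_D|\le C$ in $B_{5/8}\subset\frac78D$, by (6). By (7), $u-c\in\mathcal S(B,0,|f|+C)$ for every $c\in\mathbb R^N$ and every ball $B\subset B_{5/8}$.

Rescale with centre $x_1\in B_{1/2}$, radius $\frac18$ and a height $M'\ge2M$. Choose $M'$, depending only on the data, so that $\|\tilde b\|_{L^m(B_1)}\le\varepsilon_1$. Proposition 9 gives $\operatorname{osc}_{B_\rho(x_1)}u\le C\rho^\alpha$ for all $\rho\le\frac18$. Together with the bound on $|u|$, this proves the estimate.

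*Liouville property.* For $r\ge1$ and $|y|\ge r$, the growth assumption gives $|u(y)|/|y|^s\le Cr^{\alpha'-s}$. Hence $r^s\mathcal T_{B_r}\le Cg(Cr^{\alpha'-s})$ and $R\le Cr^{\alpha'}$. So $[u]_{C^{0,\alpha}(B_{r/2})}\le Cr^{\alpha'-\alpha}$, which tends to $0$ as $r\to\infty$. ∎

### Proof of Theorem 2

Rescaling with radius $1$ and height $M$ replaces $a$ by $aM$ and leaves $a^*$ unchanged. So we may assume $M=1$ and $\phi(1)=1$. Choose $\theta\in(0,\frac12]$ and $\omega\in(0,\frac14]$ with
$$
a^*+a(1+4\omega)\le2(1-\theta).
$$
Fix a ball $D\Subset\Omega$. Since $u$ is bounded, $f_D$ and $e_u-e$ are bounded in $\frac78D$. In that ball we therefore have
$$
|f|\le ae+b_0,\qquad u\cdot f\le a^*e+b_0,\qquad b_0=b+\text{const}.
$$

Let $B\subset\frac78D$ be a ball, and let $v=u-c$ with $|c|+\|v\|_{L^\infty(B)}\le1+4\omega$. At points of $B$ where $a|v|\le1-\theta$,
$$
f\cdot v\le(1-\theta)e+b_0|v| .
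$$
At the other points of $B$ we have $2a|v|\ge1$ and $a|c|\le a(1+4\omega)-(1-\theta)$. Thus $a^*+a|c|\le1-\theta$, and
$$
f\cdot v\le u\cdot f+|c||f|\le(1-\theta)e+3b_0\le(1-\theta)e+6ab_0|v| .
$$
By (7), $v\in\mathcal S(B,0,b_1)$ with $b_1=(1+6a)b_0+|f_D|$. This function does not depend on $B$ or $c$.

Rescale with centre $x_1\in\frac12D$, height $1$ and a small radius $r_0\le1$. By (5),
$$
\|\tilde b_1\|_{L^m(B_1)}\le r_0^{sp-n/m}\|b_1\|_{L^m(\frac78D)} .
$$
So Proposition 9 applies for some $r_0$ independent of $x_1$, and $u\in C^{0,\alpha}(\frac12D)$.

*Sharpness.* Let $\phi(t)=t^p$, $k=1$, $sp<n$ and $u(x)=x/|x|$. Then $e_u=C|x|^{-sp}$ is locally integrable, so $u\in W^{s,p}_{\rm loc}(\mathbb R^n)$. By $O(n)$-equivariance, $\int_{d>\rho}\kappa\,\delta u\,\mathrm dy$ is parallel to $u(x)$. Since $2u(x)\cdot\delta u=|\delta u|^2$,
$$
2\int_{d>\rho}\kappa\,\delta u\,\mathrm dy=u(x)\int_{d>\rho}\kappa|\delta u|^2\,\mathrm dy .
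$$
Multiply by a test function, integrate, symmetrise the left side, and let $\rho\to0$. This gives $\mathcal Lu=e_uu$ weakly. The structural inequalities hold with $a=a^*=M=1$ and $b=0$, and $u$ is discontinuous. ∎

### Proof of Theorem 3

Here $C$ and $M$ may depend on $u,u_0,f,\phi,\Omega$. Normalise $\phi(1)=1$, take $\theta=1$, and extend $f$ by zero. Fix a ball $D$ with $B_1(x)\subset\frac78D$ for all $x\in\overline\Omega$. The bounds (6) hold for this $D$.

Let $B\subset\frac78D$ be a ball with $|u_0-c|\le\ell$ in $B\setminus\Omega$. If $\eta$ is supported in $B$ and $h=0$ on $[0,\ell]$, then $\zeta=\eta\,h(|u-c|)$ vanishes outside $\Omega$. So (7) holds for such $\zeta$, with the same proof.

*Boundedness.* Taking $c=0$ and $\ell=\|u_0\|_\infty$ shows that $u\in\mathcal S(B_1(x),\ell,|f|+C)$ for all $x\in\overline\Omega$. Rescale with radius $1$ and a large height, at least $4\ell$. As in the proof of Theorem 1, Lemma 6 shows that $u$ is bounded.

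Hence $b=|f|+|f_D|\in L^m(\frac78D)$, and $u-c\in\mathcal S(B,\ell,b)$ for all $B,c,\ell$ as above.

*Decay at the boundary.* Put $\mu=\Lambda^{-1}2^{-n}8^{-q}\nu_0|B_1|$, and let $\varepsilon_0=\varepsilon_0(\mu)$ be given by Lemma 7. Choose $\alpha\in(0,\alpha_0]$, no larger than the exponent of Theorem 1, satisfying (11) with $\varepsilon_0$ in place of $\varepsilon_1$. Choose $M\ge1$ with
$$
M\ge\|u\|_\infty+\|u_0\|_\infty,\qquad M\ge4[u_0]_{C^{0,\alpha_0}},\qquad \|b\|_{L^m(\frac78D)}\le\varepsilon_0\,g(M).
$$
Let $x_0\in\partial\Omega$, $c=u_0(x_0)$ and $r_j=2^{-j}$. We claim that $|u-c|\le Mr_j^\alpha$ in $B_{r_j}(x_0)$ for all $j$. For $j=0$ this bound holds in all of $\mathbb R^n$.

Assume the claim up to $j$. Rescale $u-c$ with centre $x_0$, radius $r_j$ and height $Mr_j^\alpha$. The computations (12) and (13), now with a fixed centre in the target, give
$$
|\tilde u(y)|\le1+\varepsilon_0|y|^{s/2},\qquad \|\tilde b\|_{L^m(B_1)}\le\|b\|_{L^m(\frac78D)}/g(M)\le\varepsilon_0 .
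$$
Moreover $|\tilde u|\le\frac14$ in $B_1\setminus\tilde\Omega$, so $\tilde u\in\mathcal S(B_1,\frac14,\tilde b)$.

If $x\in B_1$ and $|\tilde u(x)|>\frac12$, then $|\delta\tilde u|/d^s\ge\frac18$ for all $y\in B_1\setminus\tilde\Omega$. By the density condition, $\tilde e(x)\ge\mu$. Lemma 7 gives $|\tilde u|\le1-\varepsilon_0\le2^{-\alpha}$ in $B_{1/2}$, which completes the induction.

Choose the representative of $u$ that is continuous in $\Omega$, by Theorem 1, and equals $u_0$ elsewhere. We have shown that
$$
|u(y)-u_0(x_0)|\le C|y-x_0|^\alpha\qquad(x_0\in\partial\Omega,\ y\in\mathbb R^n). \tag{14}
$$

*Conclusion.* Let $x\in\Omega$, let $x_0$ be a nearest boundary point, and put $r=|x-x_0|/2$. If $|y-x|\ge r/2$, then (14) gives $|u(x)-u(y)|\le C|x-y|^\alpha$.

For $|y-x|<r/2$, apply Theorem 1 to $u-u_0(x_0)$ in $B_r(x)$. By (14), this function is bounded at each point $z$ by $C\max\{r,|z-x|\}^\alpha$. By (11) and $r\le\operatorname{diam}\Omega$, we also have $r^{s-n/m}\le Cg(r^{\alpha-s})$. Hence $R\le Cr^\alpha$, and again $|u(x)-u(y)|\le C|x-y|^\alpha$.

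For two points outside $\Omega$, the bound follows from the assumption on $u_0$. ∎

## References

[BDNS] L. Behn, L. Diening, S. Nowak, T. Scharle, *The De Giorgi method for local and nonlocal systems*, arXiv:2404.04063.

[BKO] S.-S. Byun, H. Kim, J. Ok, *Local Hölder continuity for fractional nonlocal equations with general growth*, arXiv:2112.13958.

[Ca] L. Caffarelli, *Regularity theorems for weak solutions of some nonlinear systems*, Comm. Pure Appl. Math. 35 (1982).

[CCV] L. Caffarelli, C. H. Chan, A. Vasseur, *Regularity theory for parabolic nonlinear integral operators*, J. Amer. Math. Soc. 24 (2011).

[CD] L. Caffarelli, G. Dávila, *Interior regularity for fractional systems*, Ann. Inst. H. Poincaré C 36 (2019), 165–180.

[CKW] J. Chaker, M. Kim, M. Weidner, *Regularity for nonlocal problems with non-standard growth*, arXiv:2111.09182.

[Co] M. Cozzi, *Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes*, arXiv:1609.09277.

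[DKP] A. Di Castro, T. Kuusi, G. Palatucci, *Local behavior of fractional $p$-minimizers*, Ann. Inst. H. Poincaré C 33 (2016), 1279–1299.

[DMN] C. De Filippis, G. Mingione, S. Nowak, *Partial regularity in nonlocal systems I, II*, arXiv:2501.08405 and arXiv:2602.18848.

[DPV] E. Di Nezza, G. Palatucci, E. Valdinoci, *Hitchhiker's guide to the fractional Sobolev spaces*, Bull. Sci. Math. 136 (2012).

[GJS] D. Giovagnoli, D. Jesus, L. Silvestre, *$C^{1+\alpha}$ regularity for fractional $p$-harmonic functions*, arXiv:2509.26565.

[HW] S. Hildebrandt, K.-O. Widman, *On the Hölder continuity of weak solutions of quasilinear elliptic systems of second order*, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977).

[KKP] J. Korvenpää, T. Kuusi, G. Palatucci, *The obstacle problem for nonlinear integro-differential operators*, Calc. Var. Partial Differential Equations 55 (2016).

[KNS] K. Kim, S. Nowak, Y. Sire, *Fine regularity of fractional harmonic maps and applications*, arXiv:2602.15715.

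[W] M. Wiegner, *Ein optimaler Regularitätssatz für schwache Lösungen gewisser elliptischer Systeme*, Math. Z. 147 (1976).
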